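\documentclass[11pt,reqno]{amsart}

\usepackage{amsfonts, amssymb, amsmath}
\usepackage{cite}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Db}{\mathbf{D}^b}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title[On phantoms on toric fourfolds]{On phantoms and exceptional collections of maximal length on toric fourfolds}
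\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct phantom categories on smooth projective toric varieties of every dimension at least four, on a weighted projective stack of dimension four, and on a smooth toric Fano variety of Picard rank three. Each phantom is the orthogonal complement of an exceptional collection of maximal length. More generally, we prove that the derived category of any finite-dimensional algebra of global dimension at most two that is defined over $\Qbar$ embeds into the derived category of a space of each of these three kinds.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}
A phantom is a nonzero admissible subcategory of a derived category of coherent sheaves whose Grothendieck group and Hochschild homology vanish. The first examples came from surfaces of general type \cite{GO,BGKS}. Kuznetsov conjectured that in the presence of one full exceptional collection, every exceptional collection of the same length is full \cite[Conjecture 1.10]{Ku}. Krah \cite{Kr} disproved this by finding a phantom on the blowup of $\PP^2$ at ten general points. Phantoms are now known on other rational surfaces \cite{MXY,HLSZ} and for a quiver with three vertices \cite{LS}. The blowup formula carries Krah's phantom to Fano varieties of dimension four and higher, see \cite[Problem 21]{JS}. On the other hand, there are no phantoms on $\PP^2$ \cite{Pi} or on certain special blowups of it \cite{BK}.

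\smallskip

The results in the literature on toric varieties point towards fullness. Smooth projective toric Deligne-Mumford stacks have full exceptional collections \cite{Ka}. In the Fano case with Picard rank at most two there are full strong collections of line bundles \cite{BH}, and Borisov and Wang \cite{BW} proved that every strong exceptional collection of line bundles of maximal length is full. Strongness is not needed on toric varieties of Picard rank two \cite{AW} or on $(\PP^1)^3$ \cite{AA}. Borisov and Wang conjectured that their theorem holds in any Picard rank. Their motivation was to exclude one source of phantoms, which leads to the following question.

\begin{question}\label{question}
Can a smooth projective toric variety or a Fano toric DM stack have an exceptional collection of maximal length that is not full? Can this happen when the dimension or the Picard rank is small?
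\end{question}

We answer both parts affirmatively.

\begin{theorem}\label{mainphantom}
Each of the following classes contains a member $X$ with an exceptional collection of length $\rk K_0(X)$ whose orthogonal complement is a phantom:
\begin{enumerate}
\item weighted projective stacks $\PP(w_0,\ldots,w_4)$;
\item smooth projective toric varieties of dimension $d$, for any given $d\geq 4$;
\item smooth toric Fano varieties of Picard rank three.
\end{enumerate}
\end{theorem}

The stacks in (1) are Fano of Picard rank one. So even the first case of the theorem of Borisov and Wang fails, in dimension four, for collections of arbitrary objects. Our collections are not collections of line bundles, and we do not decide their conjecture as it is stated.

\smallskip

We deduce Theorem \ref{mainphantom} from Krah's theorem and an embedding theorem. We call an algebra \emph{directed over $\Q$} if it has the form $\C Q/I$, where the quiver $Q$ has no oriented cycles and $I$ is an admissible ideal generated by elements with rational coefficients.

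\begin{theorem}\label{mainembed}
Let $A$ be a finite-dimensional $\C$-algebra of global dimension at most two that is defined over $\Qbar$. Then $\Db(A)$ is equivalent to an admissible subcategory of $\Db(coh(X))$, where $X$ can be taken to be any one of the following:
\begin{enumerate}
\item a weighted projective stack of dimension four;
\item an iterated blowup, along smooth torus-invariant centers, of any prescribed smooth projective toric variety $X_0$ of dimension $d\geq 4$;
\item a smooth toric Fano variety of Picard rank three.
\end{enumerate}
If $A$ is directed over $\Q$, and if $X_0=\PP^d$ in case $(2)$, then the orthogonal complement of $\Db(A)$ is generated by an exceptional collection.
\end{theorem}

The assumption on the field of definition is necessary, see Remark \ref{necessary}. The closest earlier result is due to Orlov \cite{O2}, who embedded every enhanced category with a full exceptional collection into the derived category of a tower of projective bundles. Those towers need not be toric, and their dimension grows with the collection. In (1) and (2) the dimension does not depend on $A$.

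\smallskip

Our main idea is to encode an algebra by a graph, and then to draw the graph on a toric variety. The encoding is a derived version of the constructions of von Staudt behind Mn\"ev's universality theorem \cite{Mn}, which Payne \cite{Pa} applied to toric vector bundles. Dimension four leaves enough room to draw graphs that are not planar.

\smallskip

The paper is organized as follows. Section \ref{overview} fixes notation and gives a numerical criterion for a derived functor to be fully faithful. In Section \ref{graphs} we pass from algebras to graphs. Sections \ref{weighted}, \ref{fourfolds} and \ref{rankthree} treat the three cases of Theorem \ref{mainembed}. Theorem \ref{mainphantom} is proved in Section \ref{phantoms}, and Section \ref{comments} lists what remains open.

\section{Exceptional collections and quivers with relations}\label{overview}
We work over $\C$. Quivers are finite, algebras and modules are finite-dimensional, and $\Db(A)=\Db(\md A)$. A sequence $(E_1,\ldots,E_n)$ is an exceptional collection if $\RHom(E_i,E_i)=\C$ and $\RHom(E_j,E_i)=0$ for $j>i$. It is strong if all $\RHom(E_i,E_j)$ are concentrated in degree zero, and full if it generates the ambient category.

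\smallskip

We use three standard facts. First, a strong exceptional collection generates a subcategory equivalent to the derived category of right modules over its endomorphism algebra \cite{Bo}. Second, if $A$ has finite global dimension, then $\Db(A)$ is saturated, so any fully faithful image of it in the categories we consider is admissible \cite{BoK}. Third, an algebra whose quiver has no path of length three has global dimension at most two.

\begin{definition}
A subcategory $\mathcal{A}\subseteq\mathcal{D}$ is called complemented if it is generated by some of the members of a full exceptional collection of $\mathcal{D}$.
\end{definition}

By mutating the other members we then get $\mathcal{D}=\langle\mathcal{A},E_1,\ldots,E_k\rangle$ with all $E_i$ exceptional. In particular, a complemented subcategory of a complemented subcategory is complemented.

\begin{definition}
Let $P$ be a finite poset. A collection of type $P$ is a family of objects $(E_p)_{p\in P}$ with $\RHom(E_p,E_q)=\C$ for $p\leq q$ and $\RHom(E_p,E_q)=0$ otherwise, such that the nonzero $\Hom$ spaces have generators that are closed under composition.
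\end{definition}

Such a collection is strong exceptional. It generates a copy of $\Db(P):=\Db(\md P)$, where $\md P$ is the category of contravariant functors from $P$ to finite-dimensional vector spaces.

\smallskip

A \emph{bound quiver} $(Q,R)$ is a quiver $Q$ with a finite family $R$ of relations. Each $r\in R$ is a linear combination of paths from a vertex $s(r)$ to a vertex $t(r)$, and paths of length zero or one are allowed. Paths are composed from right to left. We write $\rep(Q,R)$ for the category of representations that satisfy the relations, and $S_i$ for the one-dimensional representation at $i$ with all arrows zero. For representations $M$ and $N$ we always put $m_i=\dim M_i$ and $n_i=\dim N_i$. We equip $\rep(Q,R)$ with the Tits form
\begin{equation*}
\langle M,N\rangle=\sum_{i\in Q_0}m_in_i-\sum_{a\in Q_1}m_{s(a)}n_{t(a)}+\sum_{r\in R}m_{s(r)}n_{t(r)}.
\end{equation*}
If $A$ has global dimension at most two, we equip $\md A$ with the Euler form $\langle M,N\rangle=\sum_k(-1)^k\dim\Ext^k_A(M,N)$.

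\begin{definition}
A linear exact functor between two such categories is called tight if it is fully faithful, its essential image is closed under extensions, and it preserves the forms.
\end{definition}

A composition of tight functors is tight. Most of our essential images are defined by requiring certain maps to be invertible, as for the perpendicular categories of Geigle and Lenzing \cite{GL}. Such a condition is closed under extensions by the five lemma.

\begin{lemma}\label{tight}
Let $B$ have global dimension at most two, and let $F\colon\mathcal{C}\to\md B$ be tight. Then $F$ induces isomorphisms on $\Hom$ and $\Ext^1$, and
\begin{equation}\label{ext2}
\dim\Ext^2_B(FM,FN)=\langle M,N\rangle-\dim\Hom(M,N)+\dim\Ext^1(M,N).
\end{equation}
If $\mathcal{C}=\md A$ with $A$ of global dimension at most two, then the induced functor $\Db(A)\to\Db(B)$ is fully faithful.
\end{lemma}
\begin{proof}
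The map on $\Ext^1$ is injective because $F$ is fully faithful, and surjective because the image is closed under extensions. Then \eqref{ext2} says that the forms agree. If $M$ is a projective $A$-module, then $\langle M,N\rangle=\dim\Hom(M,N)$, so $\RHom(FM,FN)=\Hom(M,N)$. Since projective modules generate $\Db(A)$, the last claim follows.
\end{proof}

\section{Reduction to graphs}\label{graphs}
By a graph we mean a finite graph without loops or multiple edges. The \emph{face poset} $P(\Gamma)$ of a graph $\Gamma$ consists of the empty set, the vertices and the edges, ordered by inclusion. A \emph{bipartite quiver} is a quiver without parallel arrows whose vertices are divided into left and right ones, with every arrow going from left to right.

\begin{definition}
A graph $\Gamma$ is a model of a bipartite quiver $G$ if it consists of disjoint nonempty trees $\Gamma_v$, one for each vertex $v$ of $G$, and of one further edge between $\Gamma_v$ and $\Gamma_w$ for each arrow $v\to w$.
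\end{definition}

The goal of this section is the following result.

\begin{theorem}\label{reduction}
Let $A$ be as in Theorem \ref{mainembed}. There is a bipartite quiver $G$ such that for every model $\Gamma$ of $G$ there is a fully faithful functor $\Db(A)\to\Db(P(\Gamma))$. If $A$ is directed over $\Q$, then its image is complemented.
\end{theorem}

{\bf Main idea.} We simplify the relations of $A$ in several steps. Each step adds vertices and arrows, together with exactly as many conditions as it takes to determine the new data from the old. The Tits form does not change, so by Lemma \ref{tight} no extra $\Ext^2$ appears at the end. Specifically:
\begin{enumerate}
\item we make the coefficients integral (Lemma \ref{integral});
\item we bring all relations to the form $z=\sum_l y_lx_l$ (Lemma \ref{elementary});
\item we arrange the vertices in three levels (Lemma \ref{threelevel});
\item we merge the middle level into one vertex (Lemma \ref{star});
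\item we replace the resulting algebra by a poset (Lemmas \ref{poset} and \ref{model}).
\end{enumerate}

\medskip

{\bf Details of proof.}

\begin{lemma}\label{integral}
There is a tight functor $\md A\to\rep(Q,R)$, where the relations in $R$ have integer coefficients.
\end{lemma}
\begin{proof}
Up to Morita equivalence we have $A=\C Q/I$, with $I$ an admissible ideal defined over $\Qbar$. Let $J$ be the ideal generated by the arrows. Choose relations $R\subset I$ with algebraic coefficients that give a basis of $I/(IJ+JI)$. The number of arrows from $i$ to $j$ is $\dim\Ext^1_A(S_i,S_j)$, and the number of relations from $i$ to $j$ is $\dim\Ext^2_A(S_i,S_j)$, see \cite[Section 1]{Bon}. So the Euler form of $A$ is the Tits form.

From $I=(R)+IJ+JI$ we get $I\subseteq (R)+J^k$ for all $k$. Hence $\md A$ consists of the objects of $\rep(Q,R)$ that are killed by a power of $J$. This condition is closed under extensions, so the inclusion is tight. If $A$ is directed over $\Q$, we choose $R$ with integer coefficients and stop here.

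\smallskip

Otherwise, for each vertex $i$ and each coefficient $\alpha$ that occurs in $R$, add a loop $\ell_{i,\alpha}$ at $i$ and the relation $f_\alpha(\ell_{i,\alpha})=0$. Here $f_\alpha$ is the minimal polynomial of $\alpha$ with denominators cleared. In the old relations, replace each term $\alpha p$ by $p\,\ell_{s(p),\alpha}$. Letting $\ell_{i,\alpha}$ act by $\alpha$ gives an exact fully faithful functor. It preserves the form, since each loop cancels with its relation. On an extension of two objects of the image, $\ell_{i,\alpha}-\alpha$ is nilpotent. It is also diagonalizable, because $f_\alpha$ has simple roots. So it is zero, and the functor is tight.
\end{proof}

We call a relation \emph{elementary} if it has the form
\begin{equation}\label{elem}
z=\sum_{l=1}^k y_lx_l,\qquad k\geq 0,
\end{equation}
where $z\colon s\to t$, $x_l\colon s\to j_l$ and $y_l\colon j_l\to t$ are arrows and the vertices $s,t,j_1,\ldots,j_k$ are pairwise distinct.

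\begin{lemma}\label{elementary}
Suppose that $R$ has integer coefficients. Then there is a tight functor $\rep(Q,R)\to\rep(Q',R')$, where $Q'$ has no loops and all relations in $R'$ are elementary.
\end{lemma}
\begin{proof}
Start with the vertices of $Q$ and no arrows. A \emph{copy} of a vertex $i\in Q_0$ is a new vertex $u$ with an arrow $c_u\colon i\to u$. Call a representation \emph{regular} if all $c_u$ are invertible, and in that case identify $M_u$ with $M_i$ by $c_u$. For each arrow $a\colon i\to j$ of $Q$, add a new copy $u_a$ of $i$, a new copy $w_a$ of $j$, and an arrow $u_a\to w_a$. Regular representations of this quiver are equivalent to representations of $Q$, and the forms agree.

The following operations change neither the category of regular representations nor the form on it.
\begin{itemize}
\item[(a)] Add a copy of a vertex.
\item[(b)] For distinct copies $u,u'$ of one vertex, add an arrow $\tau\colon u\to u'$ and the elementary relation $c_{u'}=\tau c_u$. Then $\tau$ acts as the identity.
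\item[(c)] Given $s$, $t$ and arrows $x_l,y_l$ as in \eqref{elem}, add a new arrow $z$ and the relation \eqref{elem}.
\end{itemize}

Let $p$ be a sum of paths in $Q$ from $i$ to $j$, with repetitions allowed. Let $u\neq w$ be copies of $i$ and $j$ that are not among the $u_a$ and $w_a$. We claim that the operations can produce an arrow $u\to w$ that acts as $p$. If $p$ is a trivial path, use (b). If $p$ is an arrow $a$, use (b) to get $u\to u_a$ and $w_a\to w$, and then compose $u\to u_a\to w_a\to w$ by using (c) twice. If $p$ is a longer path, cut it in two, take a new copy of the vertex at the cut, and use induction and (c). Finally, let $p=p_1+\cdots+p_k$ with $k\geq 0$ and each $p_l$ a path. Take new copies $w_1,\ldots,w_k$ of $j$, arrows $u\to w_l$ acting as $p_l$ and arrows $w_l\to w$ acting as the identity, and use (c). This proves the claim.

\smallskip

Write each relation of $R$, say from $i$ to $j$, as $p=q$ with $p$ and $q$ sums of paths. Take a new copy $u$ of $i$ and new copies $w$, and then $w'$, of $j$. Produce arrows $z\colon u\to w$, $x\colon u\to w'$ and $y\colon w'\to w$ that act as $p$, $q$ and the identity. Now impose the elementary relation $z=yx$. On regular representations it says that $p=q$, and it adds $m_in_j$ to the form. Thus $\rep(Q,R)$, with its form, is equivalent to the category of regular representations of the final bound quiver $(Q',R')$.
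\end{proof}

A \emph{three-level quiver} is a bound quiver of the following kind. Its vertices are divided into left, middle and right ones. Arrows go from left to middle or from middle to right, and no two are parallel. The relations are indexed by a set of pairs $(U,H)$ with $U$ on the left and $H$ on the right. The relation $(U,H)$ says that the sum of all paths from $U$ to $H$ is zero.

\begin{lemma}\label{threelevel}
Suppose that $Q$ has no loops and that all relations in $R$ are elementary. Then there is a tight functor from $\rep(Q,R)$ to the category of representations of a three-level quiver.
\end{lemma}
\begin{proof}
The middle vertices are the vertices of $Q$. Every other vertex will have one distinguished arrow, called its pivot.

For each arrow $x\colon i\to j$ of $Q$, take a left vertex $U_x$ with a pivot $U_x\to i$ and an arrow $U_x\to j$. Take a right vertex $H_x$ with a pivot $j\to H_x$ and an arrow $i\to H_x$. Impose the relation $(U_x,H_x)$.

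For each relation $r$ as in \eqref{elem}, take a left vertex $U_r$ with a pivot $U_r\to s$ and arrows to $j_1,\ldots,j_k,t$. Take a right vertex $H_r$ with a pivot $t\to H_r$ and arrows from $j_1,\ldots,j_k$. Impose the relations
$$(U_r,H_{x_l}),\quad (U_r,H_z),\quad (U_{y_l},H_r)\quad\text{and}\quad (U_r,H_r),\qquad 1\leq l\leq k.$$

Consider a representation with invertible pivots, and use them to identify the spaces at their two ends. Denote the map on $U_x\to j$ by $x$. The relation $(U_x,H_x)$ says that $i\to H_x$ acts as $-x$. The relations $(U_r,H_{x_l})$ and $(U_r,H_z)$ then say that $U_r\to j_l$ and $U_r\to t$ act as $x_l$ and $z$. The relation $(U_{y_l},H_r)$ says that $j_l\to H_r$ acts as $-y_l$. Finally, $(U_r,H_r)$ becomes \eqref{elem}. So representations with invertible pivots are equivalent to $\rep(Q,R)$.

In the form, each new vertex cancels with its pivot. An arrow $x\colon i\to j$ gives two other arrows and one relation, with total contribution $-m_in_j$. For a relation $r$, the $2k+1$ arrows other than the pivots cancel with the $2k+1$ relations that determine them, and $(U_r,H_r)$ contributes $m_sn_t$. So the forms agree.
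\end{proof}

Let $G$ be a bipartite quiver. Consider the three-level quiver with the left and right vertices of $G$, one middle vertex $o$, all possible arrows $U\to o$ and $o\to H$, and a relation $(U,H)$ for each arrow $U\to H$ of $G$. We call its algebra $C(G)$ the \emph{star algebra} of $G$. It has global dimension at most two. Its relations are distinct paths of length two, so its Euler form is its Tits form, as in Lemma \ref{integral}.

\begin{lemma}\label{star}
For every three-level quiver $(Q,R)$ there are a bipartite quiver $G$ and a tight functor $\rep(Q,R)\to\md C(G)$.
\end{lemma}
\begin{proof}
The vertices of $G$ are the left and right vertices of $Q$, which we call old, together with a left vertex $U_i$ and a right vertex $H_i$ for each middle vertex $i$. For old vertices $U,H$ and middle vertices $i,j$, the relations of $C(G)$ are:
\begin{itemize}
\item $(U_i,H_j)$, if $i\neq j$;
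\item $(U,H_j)$, if $Q$ has no arrow $U\to j$;
\item $(U_i,H)$, if $Q$ has no arrow $i\to H$;
\item $(U,H)$, if it belongs to $R$.
\end{itemize}
Consider the modules for which both maps $\bigoplus_iM_{U_i}\to M_o\to\bigoplus_iM_{H_i}$ are invertible. By the first group of relations, this amounts to a decomposition $M_o=\bigoplus_iM_i$ with $M_{U_i}=M_{H_i}=M_i$. The map $M_U\to M_o$ has a component for each middle vertex $j$. The second group of relations kills exactly the components that do not correspond to arrows of $Q$. The third group does the same for $M_o\to M_H$, and the fourth group becomes $R$. So these modules are equivalent to $\rep(Q,R)$.

Put $\sigma=\sum_im_in_i$, with the sum over middle vertices. The vertices $o,U_i,H_i$, the arrows between them and the first group of relations contribute
$$(m_on_o+2\sigma)-2m_on_o+(m_on_o-\sigma)=\sigma$$
to the form. For an old left vertex $U$, the arrow $U\to o$ and the relations $(U,H_j)$ contribute $-\sum_{U\to j}m_Un_j$. Similarly, for an old right vertex $H$ we get $-\sum_{i\to H}m_in_H$. The remaining terms are unchanged, so the forms agree.
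\end{proof}

\begin{proposition}\label{intostar}
There are a bipartite quiver $G$ and a fully faithful functor $\Db(A)\to\Db(C(G))$. If $A$ is directed over $\Q$, then its image is complemented.
\end{proposition}
\begin{proof}
For the first claim, compose the functors of Lemmas \ref{integral}--\ref{star} and apply Lemma \ref{tight}.

Let $A$ be directed over $\Q$. Then the functor of Lemma \ref{integral} is an equivalence. Let $F\colon\rep(Q,R)\to\rep(Q',R')$ be one of the other three functors, and assume by induction that $Q$ has no oriented cycles. We divide the vertices of $Q'$ into ordered blocks, so that no arrow goes from a later block to an earlier one.

\smallskip

{\bf Case of Lemma \ref{elementary}.} A block consists of a vertex $i$ and its copies, and the blocks are ordered along the arrows of $Q$. Trivial paths do not occur in $R$. So inside a block there are only the arrows $c_u$ and the arrows and relations from (b). Each arrow $\tau$ starts at some $w_a$, or ends at some $u_a$, or goes from a newer copy to an older one. No $\tau$ ends at a $w_a$ or starts at a $u_a$. Hence a block has no oriented cycles.

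{\bf Case of Lemma \ref{threelevel}.} A block consists of a middle vertex and the vertices joined to it by pivots, and the blocks are again ordered along $Q$. Each block is a tree without relations.

{\bf Case of Lemma \ref{star}.} Each old vertex is a block, and the vertices $o,U_i,H_i$ form one further block, placed between the old left and the old right vertices.

\smallskip

In each case $Q'$ has no oriented cycles, and each relation is a nonzero combination of nontrivial paths. We view $\rep(Q',R')$ inside $\md C(G)$ by the remaining tight functors, and we let $\mathcal{D}'\subseteq\Db(C(G))$ be the subcategory it generates. By Lemma \ref{tight}, each $S_u$ is exceptional, and $\RHom(S_u,S_v)=0$ unless there is a path from $u$ to $v$. So the blocks give a semiorthogonal decomposition of $\mathcal{D}'$. Each $F(S_i)$ is supported on one block. We claim that the component of each block has a full exceptional collection containing the objects $F(S_i)$ supported there.

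Suppose that the block is a tree without relations. By Lemma \ref{tight}, its component is the derived category of the tree. The object $F(S_i)$ has $\C$ at each vertex and the identity on each arrow, so it is exceptional. Every exceptional representation of a quiver without oriented cycles is a member of a full exceptional collection \cite{CB}.

The other blocks are those of Lemma \ref{elementary} and the central block of Lemma \ref{star}. Put $v_i=i$ in the first case and $v_i=U_i$ in the second. For $N$ supported on the block, the relations show that $\Hom(F(S_i),N)=N_{v_i}$. This is exact in $N$, so $\Ext^1(F(S_i),N)=0$. We also have $\langle F(S_i),N\rangle=n_{v_i}$. Indeed, in the first case each copy $u$ cancels with $c_u$, and each $\tau$ cancels with its relation. In the second case the form equals
$$(n_{U_i}+n_o+n_{H_i})-\Big(n_o+\sum_jn_{H_j}\Big)+\sum_{j\neq i}n_{H_j}=n_{U_i}.$$
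By \eqref{ext2}, $\RHom(F(S_i),N)=N_{v_i}$. Moreover, $F(S_i)$ has dimension $\delta_{ij}$ at $v_j$. So the simple objects at the vertices of the block other than the $v_i$, followed by the $F(S_i)$, form a full exceptional collection of the component.

\smallskip

This proves the claim. Hence the image of $F$ generates a complemented subcategory of $\mathcal{D}'$. Applying this to the three functors in turn finishes the proof.
\end{proof}

For a bipartite quiver $G$, let $P(G)$ be the poset that consists of the vertices of $G$ and a least element $0$, with $H<U$ for each arrow $U\to H$. A face poset $P(\Gamma)$ is of this form, with the edges of $\Gamma$ as left vertices and the vertices of $\Gamma$ as right vertices. The category $\md P(G)$ has global dimension at most two.

\begin{lemma}\label{poset}
The categories $\Db(C(G))$ and $\Db(P(G))$ are equivalent.
\end{lemma}
\begin{proof}
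The representable functors $E_0$, $E_H$, $E_U$ form a full collection of type $P(G)$. Mutating the mutually orthogonal objects $E_H$ through $E_0$ gives mutually orthogonal objects $E_H'=\Cone(E_0\to E_H)[-1]$ and a full exceptional collection $(\{E'_H\},E_0,\{E_U\})$. We have $\RHom(E'_H,E_0)=\C$ and
$$\RHom(E'_H,E_U)=\Cone\big(\Hom(E_H,E_U)\to\Hom(E_0,E_U)\big).$$
This is zero if $G$ has an arrow $U\to H$. Otherwise it is one-dimensional, spanned by the composition $E'_H\to E_0\to E_U$. So the new collection is strong, and right modules over its endomorphism algebra are $C(G)$-modules.
\end{proof}

\begin{lemma}\label{model}
If $\Gamma$ is a model of $G$, then $\Db(P(G))$ is equivalent to a complemented subcategory of $\Db(P(\Gamma))$.
\end{lemma}
\begin{proof}
For any bipartite quiver $G$, the Euler form on $\md P(G)$ is
\begin{equation}\label{eulerposet}
\langle M,N\rangle=m_0n_0-\sum_{v\in G_0}m_v(n_0-n_v)+\sum_{v\to w}m_v(n_0-n_w).
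\end{equation}
Indeed, both sides are additive in $M$ and equal $n_p$ when $M$ is represented by $p$.

For a vertex $v$ of $G$, let $T_v\subset P(\Gamma)$ consist of the vertices and edges of $\Gamma_v$ and of the edges that correspond to arrows starting at $v$. The inclusions among elements of $T_v$ form a tree. Apart from these and the inclusions of the empty set, there is exactly one inclusion for each arrow $v\to w$, namely that of a vertex in $T_w$ into an edge in $T_v$.

Given $M\in\md P(G)$, put $M_0$ at the empty set and $M_v$ at every element of $T_v$. Use identity maps inside $T_v$ and the maps of $M$ elsewhere. This identifies $\md P(G)$ with the objects of $\md P(\Gamma)$ whose maps inside each $T_v$ are invertible. In \eqref{eulerposet} for $P(\Gamma)$, the tree $T_v$ contributes
$$\big(-|T_v|+(|T_v|-1)\big)\,m_v(n_0-n_v)=-m_v(n_0-n_v).$$
So the functor is tight, and Lemma \ref{tight} applies.

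The sets $T_v$ for left $v$, the sets $T_v$ for right $v$, and $\{\emptyset\}$ are blocks of a semiorthogonal decomposition of $\Db(P(\Gamma))$. Each block is a tree without relations, and the images of the simple objects of $\md P(G)$ are the constant representations of these trees. As in Proposition \ref{intostar}, they generate a complemented subcategory by \cite{CB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Combine Proposition \ref{intostar} with Lemmas \ref{poset} and \ref{model}.
\end{proof}

To prove Theorem \ref{mainembed}, it remains to find a collection of type $P(\Gamma)$, for some model $\Gamma$ of $G$, on a space of each of the three kinds. For the last assertion of the theorem, this collection must also be part of a full exceptional collection. In the next two sections we number the vertices of $G$ by $1,\ldots,n$ and label its arrows by distinct elements of $\{1,\ldots,m\}$, where $m\geq 1$.

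\section{The case of weighted projective fourfolds}\label{weighted}
{\bf Main idea.} A rectangle with sides parallel to the axes depends on four numbers, so inclusion of rectangles can be expressed as divisibility of monomials in four variables. Points and segments are degenerate rectangles, and two segments may cross without either containing the other. A related observation on the dimension of posets appears in \cite{OR}.

\smallskip

We define a model $\Gamma$ of $G$ in the plane. Its vertices are the points $(0,i)$ for $1\leq i\leq n$, and the points $(k,i)$ such that $i$ is an end of the arrow $k$. The tree $\Gamma_i$ is the path that joins consecutive vertices at height $i$ by horizontal segments. The arrow $k\colon i\to j$ corresponds to the vertical segment from $(k,i)$ to $(k,j)$. No segment contains a vertex other than its ends. So $P(\Gamma)$ is the poset formed by these points, these segments and the empty set under inclusion.

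\begin{example}
Figure \ref{fig:1} shows $\Gamma$ for the quiver with arrows $1\to 3$ and $2\to 3$. The crossing at $(1,2)$ is not a vertex.
\end{example}

\begin{figure}[ht]
\begin{tikzpicture}[xscale=1.4,yscale=0.8]
\draw (0,1)--(1,1);
\draw (0,2)--(2,2);
\draw (0,3)--(2,3);
\draw[very thick] (1,1)--(1,3);
\draw[very thick] (2,2)--(2,3);
\foreach \x/\y in {0/1,1/1,0/2,2/2,0/3,1/3,2/3}
  \node[circle,fill,inner sep=1.6pt] at (\x,\y) {};
\foreach \y in {1,2,3}
  \node at (-0.35,\y) {$\Gamma_{\y}$};
\end{tikzpicture}
\caption{}
\label{fig:1}
\end{figure}

\begin{theorem}\label{main1}
There is a weighted projective stack $\PP(w_0,\ldots,w_4)$ with a collection of line bundles of type $P(\Gamma)$ that is part of a full exceptional collection.
\end{theorem}
\begin{proof}
Let $K=\max(m,n)$. For $p=[a,a']\times[b,b']\in P(\Gamma)$ put
$$\nu(p)=(\nu_0(p),\ldots,\nu_3(p))=(K-a,\ a',\ K-b,\ b')\in\{0,\ldots,K\}^4,$$
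and put $\nu(\emptyset)=0$. Then $p\subseteq q$ if and only if $\nu(p)\leq\nu(q)$ in each coordinate.

Let $\beta=10K$ and $w_i=\beta^4+\beta^i$ for $0\leq i\leq 3$. Let $w_4$ be a prime greater than $8K\beta^4$. Put $d_p=\sum_{i=0}^3\nu_i(p)w_i$, so that $0\leq d_p<8K\beta^4$. The line bundles $\OO(l)$ with $0\leq l<\sum_{i=0}^4 w_i$ form a full strong exceptional collection \cite{BH}, and it contains all $\OO(d_p)$.

The space $\Hom(\OO(d_p),\OO(d_q))$ has a basis of monomials $x_0^{\mu_0}\cdots x_4^{\mu_4}$ of degree $d_q-d_p$. Such a monomial has $\mu_4=0$ and $\mu_i<8K$ for all $i$. Hence the integers $c_i=\mu_i-\nu_i(q)+\nu_i(p)$ satisfy
$$\sum_{i=0}^3c_i(\beta^4+\beta^i)=0,\qquad |c_i|<\beta.$$
Reducing modulo $\beta,\beta^2,\beta^3,\beta^4$ in turn gives $c_0=c_1=c_2=c_3=0$. So the $\Hom$ space is spanned by $x^{\nu(q)-\nu(p)}$ if $p\subseteq q$, and it is zero otherwise. These monomials are closed under composition.
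\end{proof}

Together with Theorem \ref{reduction}, this proves case (1) of Theorem \ref{mainembed}.

\section{The case of smooth toric varieties of dimension at least four}\label{fourfolds}
{\bf Main idea.} The fixed points and the invariant curves of a smooth projective toric variety form a graph. We show that blowing up the vertices of a subgraph $\Gamma$, and then its edges, produces a collection of type $P(\Gamma)$. In dimension at least four, the exceptional divisor over a fixed point contains two disjoint invariant lines. This lets two paths cross without meeting, so that a model of any $G$ occurs after preliminary blowups.

\smallskip

We recall the blowup formula of \cite{O1}. Let $\pi\colon X\to Y$ be the blowup of a smooth subvariety $Z$ of codimension $c\geq 2$ in a smooth projective variety. Let $\iota\colon E\to X$ be the exceptional divisor and $\rho\colon E\to Z$ the projection. Then $\pi^*$ and the functors $\Psi_k=\iota_*(\rho^*(-)\otimes\OO_E(-kE))$ are fully faithful, and
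\begin{equation}\label{blowup}
\Db(coh(X))=\big\langle\pi^*\Db(coh(Y)),\,\Psi_0\Db(coh(Z)),\ldots,\Psi_{c-2}\Db(coh(Z))\big\rangle.
\end{equation}
All functors here are derived. Since $\rho_*\OO_E=\OO_Z$, adjunction gives
\begin{equation}\label{adjunction}
\RHom_X(\pi^*\mathcal{F},\Psi_0\mathcal{G})=\RHom_Z(\mathcal{F}|_Z,\mathcal{G}),
\end{equation}
naturally in $\mathcal{F}$ and $\mathcal{G}$.

\begin{proposition}\label{drawn}
Let $Y$ be a smooth projective toric variety of dimension at least three, and let $\Gamma$ be a subgraph of its graph of invariant curves. Let $Y'\to Y$ be the blowup of the vertices of $\Gamma$, and let $\pi\colon X\to Y'$ be the blowup of the strict transforms of the edges. Then $X$ has a collection of type $P(\Gamma)$. If $Y$ has a full exceptional collection containing $\OO_Y$, then this collection is part of a full exceptional collection.
\end{proposition}
\begin{proof}
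Let $D_v\subset Y'$ be the exceptional divisor over a vertex $v$, and let $C_e\subset Y'$ be the strict transform of an edge $e$. Distinct invariant curves meet only at fixed points, where their tangent directions differ. So the curves $C_e\cong\PP^1$ are pairwise disjoint. The curve $C_e$ meets $D_v$ transversally in one point if $v\in e$, and is disjoint from $D_v$ otherwise. Put
$$E_\emptyset=\OO_X,\qquad E_v=\pi^*\OO_{D_v},\qquad E_e=\Psi_0(\omega_{C_e})[1].$$
By \eqref{blowup} for the two blowups, $(E_\emptyset,\{E_v\},\{E_e\})$ is an exceptional collection. Since $\omega_{C_e}$ belongs to a full exceptional collection on $C_e$, the same formula proves the last claim. Distinct objects $E_v$ have disjoint supports, and so do distinct objects $E_e$.

We compute the remaining morphisms by \eqref{adjunction}. We have
$$\RHom(E_\emptyset,E_v)=H^*(D_v,\OO_{D_v})=\C,\qquad \RHom(E_\emptyset,E_e)=H^*(C_e,\omega_{C_e})[1]=\C.$$
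If $v\notin e$, then $\RHom(E_v,E_e)=0$. If $v\in e$ and $x=D_v\cap C_e$, then
$$\RHom(E_v,E_e)=\RHom_{C_e}(\OO_x,\omega_{C_e})[1]=\C.$$
All these spaces are in degree zero. Composition with the restriction map $E_\emptyset\to E_v$ is the map
$$\Ext^1_{C_e}(\OO_x,\omega_{C_e})\to\Ext^1_{C_e}(\OO_{C_e},\omega_{C_e}).$$
It is Serre dual to $H^0(\OO_{C_e})\to H^0(\OO_x)$, so it is an isomorphism. Fix generators $E_\emptyset\to E_e$. For each $v\in e$, choose the generator $E_v\to E_e$ whose composition with $E_\emptyset\to E_v$ is the fixed one. These generators are closed under composition.
\end{proof}

\begin{lemma}\label{grid}
Let $X_0$ be a smooth projective toric variety of dimension $d\geq 4$. There is an iterated blowup $Y\to X_0$ along smooth invariant centers such that the graph of invariant curves of $Y$ contains a model of $G$.
\end{lemma}
\begin{proof}
Let $e_1,\ldots,e_d$ generate a maximal cone of the fan of $X_0$. Perform star subdivisions at $e_1+ke_2$ for $k=1,\ldots,m+2$, and then at $e_3+ie_4$ for $i=1,\ldots,n+2$. Each of them blows up a smooth invariant subvariety of codimension two. For $0\leq k\leq m+1$ and $0\leq i\leq n+1$, the new fan contains the maximal cone generated by
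$$e_1+ke_2,\quad e_1+(k+1)e_2,\quad e_3+ie_4,\quad e_3+(i+1)e_4,\quad e_5,\ldots,e_d.$$
Let $p_{k,i}$ be its fixed point. Invariant curves join $p_{k,i}$ to $p_{k+1,i}$ and to $p_{k,i+1}$ whenever these are defined, because the cones share a facet.

Let $Y$ be the blowup of the points $p_{k,i}$ with $1\leq k\leq m$ and $1\leq i\leq n$. On the exceptional divisor $\PP^{d-1}$ over $p_{k,i}$, let $a^{\pm}_{k,i}$ be the fixed points given by the directions towards $p_{k\pm1,i}$. Let $b^{\pm}_{k,i}$ be those given by the directions towards $p_{k,i\pm1}$. These four points are distinct, and any two of them lie on an invariant line. Using these lines and the strict transforms of the curves above, we get pairwise disjoint paths
\begin{equation*}
\begin{split}
\mathrm{Row}_i&=(a^-_{1,i},\,a^+_{1,i},\,a^-_{2,i},\,a^+_{2,i},\ldots,a^+_{m,i}),\\
\mathrm{Col}_k&=(b^-_{k,1},\,b^+_{k,1},\,b^-_{k,2},\,b^+_{k,2},\ldots,b^+_{k,n}).
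\end{split}
\end{equation*}
Let $\ell_{k,i}$ be the line through $a^-_{k,i}$ and $b^-_{k,i}$. Define the tree $\Gamma_i$ as the union of $\mathrm{Row}_i$ with $\ell_{k,i}\cup\mathrm{Col}_k$ for all arrows $k$ that start at $i$. For an arrow $k\colon i\to j$, the line $\ell_{k,j}$ joins $\Gamma_i$ to $\Gamma_j$. These trees and lines form a model of $G$.
\end{proof}

\begin{theorem}\label{main2}
Case $(2)$ of Theorem \ref{mainembed} holds.
\end{theorem}
\begin{proof}
The embedding comes from Theorem \ref{reduction}, Lemma \ref{grid} and Proposition \ref{drawn}. The centers of the blowups in Lemma \ref{grid} are smooth projective toric varieties, so they have full exceptional collections \cite{Ka}. If $X_0=\PP^d$, then \eqref{blowup} extends the pullback of $(\OO,\ldots,\OO(d))$ to a full exceptional collection on $Y$. So the last claim of Proposition \ref{drawn} applies.
\end{proof}

\section{The case of Fano varieties with $\rk(\Pic(X))=3$}\label{rankthree}
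{\bf Main idea.} We attach a variable $z_v$ to each vertex of $\Gamma$ and the monomial $z_vz_w$ to each edge. The degrees of the variables are chosen so that there are no unwanted morphisms.

\begin{theorem}\label{main3}
For every graph $\Gamma$ there is a smooth toric Fano variety of Picard rank three with a collection of line bundles of type $P(\Gamma)$ that is part of a full exceptional collection.
\end{theorem}
\begin{proof}
Label the vertices of $\Gamma$ by distinct elements of $\{1,\ldots,r\}$, where $r\geq 3$. We view the elements of $P(\Gamma)$ as subsets of size at most two. For a multiset $I$ in $\{1,\ldots,r\}$ put $b_I=\sum_{v\in I}2^v$. A multiset of size at most two is determined by its size and by $b_I$.

Let $N=r2^{r+1}$ and $Z=\PP^N\times\PP^N$, and put $\mathcal{M}=\OO(1,-1)$. Then $H^*(Z,\mathcal{M}^c)=0$ for $0<|c|\leq N$. Let $\pi\colon X\to Z$ be the projective bundle with tautological class $\xi$ such that
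$$\pi_*\OO(\xi)=\bigoplus_{v=1}^r\mathcal{M}^{2^v}.$$
This is a smooth toric variety of Picard rank three. The class $\xi'=\xi+\pi^*(0,2^r+1)$ is ample, because all the line bundles $\OO(2^v,2^r+1-2^v)$ are ample. With $b=\sum_{v=1}^r2^v<2^{r+1}$, we have
$$-K_X=r\xi'+\pi^*\big(N+1-b,\ N+1+b-r(2^r+1)\big).$$
Both entries are positive, so $X$ is Fano.

For $I\in P(\Gamma)$ put $\mathcal{L}_I=\OO(|I|\xi)\otimes\pi^*\mathcal{M}^{-b_I}$. These line bundles belong to the full exceptional collection
$$\OO(k\xi)\otimes\pi^*\OO(i,j),\qquad 0\leq k<r,\quad -N\leq i\leq 0\leq j\leq N,$$
given by the projective bundle formula \cite{O1}. If $|J|<|I|$, then $\RHom(\mathcal{L}_I,\mathcal{L}_J)=0$ because $r\geq 3$. Otherwise
$$\RHom(\mathcal{L}_I,\mathcal{L}_J)=\bigoplus_{|I'|=|J|-|I|}H^*\big(Z,\mathcal{M}^{\,b_{I'}+b_I-b_J}\big),$$
with the sum over multisets $I'$. All exponents have absolute value at most $2^{r+1}\leq N$. So a summand is nonzero exactly when $J$ is the multiset union of $I$ and $I'$. Let $z_v$ be the section of $\OO(\xi)\otimes\pi^*\mathcal{M}^{-2^v}$ given by the $v$-th summand. Then $\RHom(\mathcal{L}_I,\mathcal{L}_J)$ is spanned by $\prod_{v\in J\setminus I}z_v$ if $I\subseteq J$, and it is zero otherwise.
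\end{proof}

Together with Theorem \ref{reduction}, this proves case (3) and completes the proof of Theorem \ref{mainembed}.

\section{Exceptional collections of maximal length that are not full}\label{phantoms}
We now locate Krah's phantom inside the derived category of an algebra of global dimension at most two. Let $S$ be the blowup of $\PP^2$ at ten points. Let $H$ be the pullback of the class of a line, and let $C_1,\ldots,C_{10}$ be the exceptional curves. The group $K_0(S)$ is free of rank $13$. Put
$$D_i=-6H+2\sum_{j=1}^{10}C_j-C_i,\qquad F=-19H+6\sum_{j=1}^{10}C_j.$$

\begin{theorem}\label{krah}
\cite[Theorem 1.1]{Kr} If the ten points are general, then
$$\big(\OO,\ \OO(D_1),\ldots,\OO(D_{10}),\ \OO(F),\ \OO(2F)\big)$$
is an exceptional collection on $S$ that is not full. Its orthogonal complement is a phantom.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainphantom}]
Rational points are Zariski dense in $(\PP^2)^{10}$, so we may take the ten points in Theorem \ref{krah} to be rational. Let $\mathcal{P}$ be the left orthogonal of Krah's collection. Let $\mathcal{A}\subset\Db(coh(S))$ consist of the objects $\mathcal{F}$ with $\RHom(\mathcal{F},\OO)=0$. Then
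\begin{equation}\label{first}
\mathcal{A}=\big\langle\OO(D_1),\ldots,\OO(D_{10}),\,\OO(F),\,\OO(2F),\,\mathcal{P}\big\rangle.
\end{equation}
On the other hand, \eqref{blowup} gives
\begin{equation}\label{second}
\mathcal{A}=\big\langle\OO(H),\,\OO(2H),\,\OO_{C_1},\ldots,\OO_{C_{10}}\big\rangle.
\end{equation}
We have $\RHom(\OO(H),\OO(2H))=\C^3$ and $\RHom(\OO(kH),\OO_{C_i})=\C$, and the sheaves $\OO_{C_i}$ are mutually orthogonal. So the collection \eqref{second} is strong, and $\mathcal{A}\cong\Db(A)$ for an algebra $A$ whose quiver has no path of length three. Thus $A$ has global dimension at most two. It is directed over $\Q$, because $S$ and the collection \eqref{second} are defined over $\Q$.

Apply Theorem \ref{mainembed} to $A$, with $X_0=\PP^d$ in case (2). In each case we get $\Db(coh(X))=\langle\mathcal{A},E_1,\ldots,E_k\rangle$ with all $E_i$ exceptional. By \eqref{first},
$$\Db(coh(X))=\langle L_1,\ldots,L_{12},\,\mathcal{P},\,E_1,\ldots,E_k\rangle,$$
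where the $L_i$ are the images of the twelve line bundles. Since $K_0(\mathcal{P})=0$, the exceptional collection $(L_1,\ldots,L_{12},E_1,\ldots,E_k)$ has length $\rk K_0(X)$. Its orthogonal complement is a mutation of $\mathcal{P}$, so it is equivalent to $\mathcal{P}$ and is a phantom.
\end{proof}

\section{Comments}\label{comments}

\begin{remark}\label{necessary}
Theorem \ref{mainembed} has a converse. Let $X$ be a smooth projective toric variety, and let $T$ be the image of $A$ under a linear exact fully faithful functor $\Db(A)\to\Db(coh(X))$. Then $\Ext^i(T,T)=0$ for $i\neq 0$. So $T$ is a point of the moduli stack of complexes on $X$, which is locally of finite type over $\Qbar$ \cite{Li}. This point is open because $\Ext^1(T,T)=0$. Hence $T$ and its endomorphism algebra are defined over $\Qbar$. Thus the derived category of an algebra of global dimension at most two embeds into that of a smooth projective toric fourfold if and only if the algebra is defined over $\Qbar$.
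\end{remark}

We do not know whether a toric variety or stack of dimension three can contain a phantom. Proposition \ref{drawn} holds for threefolds, but their graphs of invariant curves are planar, and Theorem \ref{reduction} gives no planar models in general. A phantom in $\Db(P(\Gamma))$ for a planar graph $\Gamma$ would be the natural thing to look for. We also do not know whether Picard rank three can be lowered to two for smooth toric varieties.

\smallskip

Our construction starts from line bundles on $S$, but their images on $X$ are complexes. It would be interesting to know in which dimensions, and for which Picard ranks, a toric phantom can be the complement of a collection of line bundles. For varieties, the Picard rank would have to be at least three by \cite{AW}.

\end{document}
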